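\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newenvironment{pf}{\par\noindent{\bf Proof.}\enspace\ignorespaces}{\qed\par\medskip}
\newenvironment{pfof}[1]{\par\noindent{\bf Proof of Theorem \ref{#1}.}\enspace\ignorespaces}{\qed\par\medskip}

\newcommand{\bQ}{{\mathbb{Q}}}
\newcommand{\bF}{{\mathbb{F}}}
\newcommand{\bP}{{\mathbb{P}}}
\newcommand{\bZ}{{\mathbb{Z}}}
\newcommand{\Qbar}{{\overline{\bQ}}}
\newcommand{\cU}{{\mathcal{U}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}

\title[Curves of large genus with many rational points]{On curves of large genus with many points over a fixed number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
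\maketitle

\begin{abstract}
We prove that for every constant $c$ there is a number field over
which there exist curves of arbitrarily large genus $g$ with more than
$cg$ rational points. Thus the analogue of Ihara's constant for number
fields is unbounded. The curves are defined over $\bQ$ and form a
tower of double coverings.
\end{abstract}

\section{Introduction}

Let $K$ be a number field, and let $B(K,g)$ be the supremum of
$\#C(K)$ over the smooth, projective, geometrically connected curves
$C$ of genus $g\ge2$ defined over $K$. Is there an absolute constant
$c$ such that, for each $K$, we have $B(K,g)\le cg$ for all large $g$?
In other words, is
$$
A(K):=\limsup_{g\to\infty}\frac{B(K,g)}{g}
$$
bounded independently of $K$? A single curve acquires as many points
as we like when the field is enlarged. The difficulty is that one field
has to serve for infinitely many genera.

Caporaso, Harris and Mazur \cite{CHM2} showed that Lang's conjecture
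implies that $B(K,g)$ is finite, and they raised the problem of how
such bounds grow with $g$ (see \cite{CHM1} and \cite{CHM3}).
Constructions of Brumer and Mestre, discussed in \cite{CHM1}, give
curves with $8g+12$ points over $\bQ$, so $A(K)\ge 8$ for every $K$.
They also give curves with $16(g+1)$ points, over fields which depend
on $g$. We know of no earlier proof that $A(K)>16$ for some $K$.

Over a finite field $\bF_q$ the same limit is Ihara's constant $A(q)$
\cite{Ih}. Serre \cite{Se} proved that $A(q)\gg\log q$ by means of
towers in which many points split completely, shown to be infinite by
the theorem of Golod and Shafarevich \cite{GS}. Recently Keller and
Pagano \cite{KP}, and also Chenal \cite{Ch}, used that theorem to
construct arithmetic surfaces with infinite fundamental group. In
particular, \cite[Theorem 1.2]{KP} gives, for every sufficiently large
$\gamma$, a curve of genus $\gamma$ over $\bQ$ with an infinite
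unramified tower in which a rational point splits completely. One split
point contributes $1/(\gamma-1)$ to the limiting ratio of points to
genus.

We show that the answer to the question above is negative.

\begin{thm}\label{Mthm}
For every sufficiently large integer $n$ there are a number field
$K_n$, of degree at most $\exp(n^{25\log n})$, and curves
$C_1,C_2,\dots$ over $\bQ$, whose genera $g(C_j)$ tend to infinity,
such that
$$
\#C_j(K_n)\ \ge\ \frac n4\, g(C_j)\qquad\mbox{for all } j.
$$
Hence $A(K)\ge n/4$ for every number field $K\supseteq K_n$, and
$\sup_K A(K)=\infty$.
\end{thm}

The method also produces unramified towers over curves of every genus
$\gamma\ge2$, at the cost of a finite extension of $\bQ$. In the
language of Frey, Kani and V\"olklein \cite{FKV}, the following curves
have infinite $K$-rational geometric fundamental group.

\begin{thm}\label{genus}
Let $\gamma\ge2$ and let $Y$ be the curve
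$w^2=z(z-1)\cdots(z-2\gamma)$. There are a number field $K$ and an
infinite tower of geometrically connected unramified Galois coverings
of $Y_K$ in which every point of $Y(\bQ)$ splits completely.
\end{thm}

To prove these results we compare two numbers of generators. The
pro-$2$ fundamental group of the affine line with $n$ points removed
needs $n$ generators. The Galois action on the fibres over a rational
point needs only one generator for each bad prime, and one more for the
real place. Golod \cite{Go} saw that a group on $n$ generators can be
kept infinite while its subgroups with fewer generators are made
finite, by imposing relations of large depth. Hajir, Maire and
Ramakrishna \cite{HMR} used relations of this kind to cut towers of
number fields. We apply Golod's idea to the decomposition groups of
about $n^2$ rational points at once, and we absorb their finite images
into the field of constants. Passing to a quotient of the geometric
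fundamental group on which Galois acts trivially goes back, in the
abelian case, to Katz and Lang \cite{KL}, and its combination with the
Golod--Shafarevich theorem is due to \cite{KP} and \cite{Ch}.

We do not decide whether $A(K)$ is finite for a given $K$. Nor do our
towers bear on the generic bounds of \cite{CHM1} and \cite{CHM3}, which
disregard finitely many curves of each genus.

\section{Translation to Group Theory}\label{sec2}

Let $Y$ be a smooth, projective, geometrically connected curve over
$\bQ$, let $\Sigma\subset Y(\bQ)$ be a finite set, and put
$U=Y\setminus\Sigma$. Fix $x_0\in U(\bQ)$, and let $\Pi$ be the maximal
pro-$2$ quotient of $\pi_1(U_\Qbar,x_0)$. We will work in the following
two cases.
\begin{itemize}
\item[(a)] $Y=\bP^1$ with coordinate $z$,
$\Sigma=\{1,2,\dots,n,\infty\}$ with $n\ge4$, and $x_0=0$. Here we put
$d=n$ and $e=0$.
\item[(b)] $Y$ is the curve of Theorem \ref{genus}, $\Sigma$ is empty,
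and $x_0$ is the point at infinity. Here we put $d=2\gamma$ and $e=1$.
\end{itemize}
In both cases $\Pi$ has a presentation as a pro-$2$ group with $d$
generators $y_1,\dots,y_d$ and $e$ relations. In case (b) the relation
is a product of commutators. Thus $\Pi/\Phi(\Pi)\cong(\bZ/2\bZ)^d$,
where $\Phi$ denotes the Frattini subgroup.

Write $G_\bQ=\Gal(\Qbar/\bQ)$. The point $x_0$ gives a decomposition
$$
\pi_1(U,x_0)=\pi_1(U_\Qbar,x_0)\rtimes G_\bQ,
$$
and hence an action of $G_\bQ$ on $\Pi$. This action is trivial on
$\Pi/\Phi(\Pi)$. Indeed, in case (a) the dual of this group has a basis
given by the coverings $w^2=z-b$, for $b=1,\dots,n$. In case (b) the
group is the $2$-torsion of the jacobian, and all the Weierstrass
points are rational.

The automorphisms of $\Pi$ which are trivial on $\Pi/\Phi(\Pi)$ form a
pro-$2$ group \cite[Chapter 5]{DDMS}. So the image $G$ of $G_\bQ$ in
$\Aut(\Pi)$ is a pro-$2$ group, and we get a surjection onto a pro-$2$
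group
$$
q:\pi_1(U,x_0)\longrightarrow E:=\Pi\rtimes G .
$$
We write the elements of $E$ as $h=(c(h),\bar h)$, with $c(h)\in\Pi$
and $\bar h\in G$, and we view $\Pi$ and $G$ as subgroups of $E$.

Each $x\in U(\bQ)$ gives a section $\sigma_x:G_\bQ\to\pi_1(U,x_0)$,
well defined up to conjugation by $\pi_1(U_\Qbar,x_0)$. We fix one for
each $x$, taking for $x_0$ the section used above, and we put
$$
\varphi_x=q\circ\sigma_x,\qquad H_x=\varphi_x(G_\bQ)\subseteq E .
$$
Then $H_{x_0}=G$. Every $H_x$ maps onto $G$, so that $E=\Pi H_x$.

Let $X\subset U(\bQ)$ be a finite set containing $x_0$, and let $K$ be
a number field. By a \emph{tower split at $X$ over $K$} we mean an
infinite sequence
$$
Y=C_0\longleftarrow C_1\longleftarrow C_2\longleftarrow\cdots
$$
of maps of degree $2$ between smooth, projective, geometrically
connected curves over $\bQ$, with the following properties.
\begin{itemize}
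\item[(i)] Each $C_j\to Y$ is unramified outside $\Sigma$, and is
Galois over $K$.
\item[(ii)] All the points of $C_j$ lying over $X$ are defined over
$K$.
\item[(iii)] Over $\Qbar$, the covering $C_d\to Y$ is the one given by
$\Phi(\Pi)$.
\end{itemize}

\begin{lem}\label{tower}
For each $x\in X$ let $N_x$ be an open normal subgroup of $H_x$ whose
image in $G$ is contained in $N_{x_0}$. Let $M$ be the closed normal
subgroup of $E$ generated by the $N_x$, and let $K$ be the fixed field
of $\bigcap_{x\in X}\varphi_x^{-1}(N_x)$. Suppose that $M\cap\Pi$ is
contained in $\Phi(\Pi)$ and has infinite index in $\Pi$. Then there is
a tower split at $X$ over $K$, and
$[K:\bQ]\le\prod_{x\in X}[H_x:N_x]$.
\end{lem}

\begin{pf}
The group $\Gal(K/\bQ)$ embeds in $\prod_x H_x/N_x$, which gives the
bound on the degree. The image of $M$ in $G$ is contained in $N_{x_0}$,
and $N_{x_0}\subseteq M$. Hence $M=(M\cap\Pi)\rtimes N_{x_0}$.

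We construct a chain $\Pi=\Pi_0\supset\Pi_1\supset\cdots$ of open
subgroups of $\Pi$, all normal in $E$ and containing $M\cap\Pi$, with
$[\Pi_j:\Pi_{j+1}]=2$. Since $E$ acts trivially on $\Pi/\Phi(\Pi)$, we
can start with any such chain from $\Pi$ to $\Pi_d=\Phi(\Pi)$. Given
$\Pi_j$ with $j\ge d$, the pro-$2$ group $\Pi_j/(M\cap\Pi)$ is finitely
generated and nontrivial. The pro-$2$ group $E$ acts on its Frattini
quotient, so it preserves a hyperplane, and we take for $\Pi_{j+1}$ the
preimage of this hyperplane.

The set $\Omega_j=E/(\Pi_j\rtimes G)$ has $2^j$ elements. Through $q$
it defines a finite \'etale covering of $U$ over $\bQ$, and we let
$C_j$ be the smooth compactification of this covering. The group $\Pi$
acts transitively on $\Omega_j$, with normal stabilizer $\Pi_j$. Thus
$C_j$ is geometrically connected, $C_j\to Y$ is Galois over $\Qbar$,
and (iii) holds.

The fibre over $x\in X$ is $\Omega_j$, with $G_\bQ$ acting through
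$\varphi_x$. As $M$ is normal in $E$ and contained in
$\Pi_j\rtimes G$, it acts trivially on $\Omega_j$. Since
$\varphi_x(\Gal(\Qbar/K))\subseteq M$, we obtain (ii). Finally, a
covering transformation is determined by the image of one point over
$x_0$. All these points are defined over $K$, so the covering
transformations are too, and (i) follows.
\end{pf}

\section{Descent and Points with Few Bad Primes}\label{sec3}

Let $S$ be the set of primes $p\le d$, and for a finite set of primes
$T$ write $\bZ_T=\bZ[1/p:p\in T]$. In both cases $2\in S$, the curve
$Y$ has a smooth proper model over $\bZ_S$, and the points of
$\Sigma\cup\{x_0\}$ extend to pairwise disjoint sections of this model.
Let $\cU$ be the complement in the model of the sections given by
$\Sigma$.

For $x\in U(\bQ)$, let $S_x$ be the union of $S$ and the set of primes
outside $S$ at which $x$ meets $\Sigma$. In case (b) we always have
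$S_x=S$. In case (a), if $x$ is an integer, then $S_x$ consists of $S$
and the prime factors of $(x-1)\cdots(x-n)$.

The next lemma is a form of the Chevalley--Weil theorem.

\begin{lem}\label{generators}
The group $H_x$ is topologically generated by $\#S_x+1$ elements.
\end{lem}

\begin{pf}
The scheme $\cU$ is the complement of a relative normal crossings
divisor in a smooth proper $\bZ_S$-scheme with geometrically connected
fibres. It has the section $x_0$, and $2$ is invertible in $\bZ_S$.
Under these hypotheses, \cite[XIII, 4.3 and 4.4]{SGA1} gives an exact
sequence
$$
1\longrightarrow\Pi\longrightarrow\pi_1'(\cU)\longrightarrow
\pi_1(\Spec\bZ_S)\longrightarrow1,
$$
split by $x_0$. Here $\pi_1'(\cU)$ is the quotient of $\pi_1(\cU,x_0)$
by the image of the kernel of $\pi_1(U_\Qbar,x_0)\to\Pi$. It follows
that the action of $G_\bQ$ on $\Pi$ factors through
$\pi_1(\Spec\bZ_S)$, and that $q$ factors through $\pi_1(\cU,x_0)$.

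The point $x$ extends to a morphism $\Spec\bZ_{S_x}\to\cU$. Therefore
$\varphi_x$ is unramified at the primes outside $S_x$. Since $H_x$ is a
pro-$2$ group, $H_x/\Phi(H_x)$ is the Galois group of a subfield of
$\bQ(\sqrt{-1},\sqrt p:p\in S_x)$. Its dimension over $\bF_2$ is thus
at most $\#S_x+1$, and the Burnside basis theorem gives the result.
\end{pf}

In case (a) there are many more than $n$ points for which this number
of generators is less than $n$.

\begin{lem}\label{points}
In case (a), if $n$ is large enough, there is a set of integers
$X\subset\{0\}\cup(n,n^2]$ which contains $0$, has at least $n^2/8$
elements, and satisfies $\#S_x+1\le 5n/6$ for all $x\in X$.
\end{lem}

\begin{pf}
For an integer $x\in(n,n^2]$, let $\nu(x)$ be the number of primes
$p>n$ dividing $(x-1)\cdots(x-n)$. For fixed $b\in\{1,\dots,n\}$ the
numbers $x-b$ are distinct positive integers less than $n^2$, so at
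most $n^2/p$ of them are multiples of $p$. By Mertens' theorem,
$$
\sum_{n<x\le n^2}\nu(x)\le n\sum_{n<p\le n^2}\frac{n^2}{p}
=(\log2+o(1))\,n^3 .
$$
Hence $\nu(x)>4n/5$ for at most $(\frac54\log2+o(1))n^2$ values of $x$.
Let $X$ consist of $0$ and the remaining values. As
$\frac54\log 2<0.867<\frac78$, we have $\#X\ge n^2/8$ for large $n$.
For $x\in X$ we have $\#S_x\le\#S+4n/5$, and $\#S=o(n)$.
\end{pf}

\section{A Golod--Shafarevich Argument}\label{sec4}

Let $H$ be a pro-$2$ group topologically generated by $s$ elements, and
let $J$ be the augmentation ideal of $\bF_2[[H]]$. The Zassenhaus
filtration of $H$ is defined by
$$
D_j(H)=\{h\in H\ :\ h-1\in J^j\},\qquad j\ge1 .
$$
We recall its standard properties (see \cite[Chapter 7]{Ko} or
\cite[Chapters 11 and 12]{DDMS}). The $D_j(H)$ are open normal
subgroups which form a basis of neighbourhoods of $1$, with $D_1(H)=H$
and $D_2(H)=\Phi(H)$. A surjection $H\to H'$ maps $D_j(H)$ onto
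$D_j(H')$. The map $h\mapsto h-1$ embeds $D_j(H)/D_{j+1}(H)$ in
$J^j/J^{j+1}$, and it is an isomorphism for $j=1$. In particular
\begin{equation}\label{dim}
\dim_{\bF_2}D_j(H)/D_{j+1}(H)\le s^j .
\end{equation}

We will use the Golod--Shafarevich theorem in the form due to Vinberg
\cite{Vi}; see \cite[\S3.1]{Er} or \cite[\S1.2]{HMR}.

\begin{thm}[Golod--Shafarevich, Vinberg]\label{GSthm}
Let $F$ be the free pro-$2$ group on $d$ generators, and let $(r_i)$ be
a finite or countable family with $r_i\in D_{k_i}(F)$ and $k_i\ge2$. If
$1-dt+\sum_it^{k_i}<0$ for some $t\in(0,1)$, then the quotient of $F$
by the closed normal subgroup generated by the $r_i$ is infinite.
\end{thm}

We first check that deep elements of $H_x$ give deep relations in
$\Pi$.

\begin{lem}\label{depth}
Let $j\ge1$ and $x\in U(\bQ)$.
\begin{enumerate}
\item If $h\in D_j(H_x)$, then $c(h)\in D_j(\Pi)$.
\item If $u\in D_j(G)$ and $y\in\Pi$, then
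$y^{-1}u(y)\in D_{j+1}(\Pi)$.
\end{enumerate}
\end{lem}

\begin{pf}
Let $\Lambda=\bF_2[[\Pi]]$, let $I$ be its augmentation ideal, and put
$I^0=\Lambda$. The group $G$ acts on $\Lambda$ by ring automorphisms.
It acts trivially on $I/I^2\cong\Pi/\Phi(\Pi)$, and hence on every
$I^i/I^{i+1}$. The formula
$$
h*\lambda=c(h)\,\bar h(\lambda)
$$
defines a continuous linear action of $E$ on $\Lambda$. Since
$c(h)\equiv1\pmod I$, this action also preserves each $I^i$ and is
trivial on $I^i/I^{i+1}$.

Thus $\Lambda$ is a module over $\bF_2[[H_x]]$, whose augmentation
ideal $J$ maps $I^i$ into $I^{i+1}$. So $J^j$ maps $I^i$ into
$I^{i+j}$, and
$$
h*\lambda\equiv\lambda\pmod{I^{i+j}}\qquad
\mbox{for } h\in D_j(H_x),\ \lambda\in I^i .
$$
Taking $i=0$ and $\lambda=1$ gives (1). Taking $x=x_0$, $h=u$, $i=1$
and $\lambda=y-1$ gives $u(y)\equiv y\pmod{I^{j+1}}$, which is (2).
\end{pf}

\begin{prop}\label{infinite}
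Let $X\subset U(\bQ)$ be a finite set containing $x_0$, and suppose
that every $H_x$ with $x\in X$ is topologically generated by $s$
elements. Let $m\ge2$ be an integer and $t$ a real number with
$0<t<1/s$, such that
\begin{equation}\label{test}
1-dt+et^2+(\#X-1+dt)\,\frac{(st)^m}{1-st}<0 .
\end{equation}
Let $M$ be the closed normal subgroup of $E$ generated by the groups
$D_m(H_x)$, $x\in X$. Then $M\cap\Pi$ is contained in $\Phi(\Pi)$ and
has infinite index in $\Pi$.
\end{prop}

\begin{pf}
By \eqref{dim}, for each $x\in X$ and each $j\ge m$ there is a set
$T_{x,j}\subset D_j(H_x)$ of at most $s^j$ elements which generates
$D_j(H_x)/D_{j+1}(H_x)$. The union of the $T_{x,j}$ for $j\ge m$
generates $D_m(H_x)$ topologically. Let $R$ be the closed normal
subgroup of $\Pi$ generated by the elements
$$
\begin{array}{ll}
y_a^{-1}u(y_a), & 1\le a\le d,\quad u\in T_{x_0,j},\quad j\ge m,\\[1mm]
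c(h), & x\in X\setminus\{x_0\},\quad h\in T_{x,j},\quad j\ge m .
\end{array}
$$
By Lemma \ref{depth}, those of the first kind lie in $D_{j+1}(\Pi)$ and
those of the second kind in $D_j(\Pi)$. In particular
$R\subseteq D_2(\Pi)=\Phi(\Pi)$.

Lift these elements to the corresponding terms of the filtration of the
free pro-$2$ group on $y_1,\dots,y_d$, and add the $e$ relations of
$\Pi$, which lie in $D_2$. We get a presentation of $\Pi/R$ for which
the expression in Theorem \ref{GSthm} is at most
$$
1-dt+et^2+\sum_{j\ge m}\left(d\,s^jt^{j+1}+(\#X-1)\,s^jt^j\right).
$$
This is the left side of \eqref{test}, so $\Pi/R$ is infinite. It
remains to show that $M\cap\Pi\subseteq R$.

Let $\pi:\Pi\to\Pi/R$ be the projection. For $u\in T_{x_0,j}$ the
homomorphisms $\pi\circ u$ and $\pi$ agree on $y_1,\dots,y_d$, so they
are equal. The elements $u\in G$ with $\pi\circ u=\pi$ form a closed
subgroup, which therefore contains $D_m(G)$. Consequently
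$$
\psi:\Pi\rtimes D_m(G)\longrightarrow\Pi/R,\qquad
\psi(h)=\pi(c(h)),
$$
is a continuous homomorphism.

For $x\in X$, the group $D_m(H_x)$ projects onto $D_m(G)$, so it lies
in the domain of $\psi$. The sets $T_{x,j}$ lie in $\ker\psi$: this
holds by the definition of $R$ if $x\ne x_0$, and because $c$ is
trivial on $G$ if $x=x_0$. Hence $D_m(H_x)\subseteq\ker\psi$. Now
$E=\Pi H_x$, and $H_x$ normalizes $D_m(H_x)$. So every conjugate of
$D_m(H_x)$ in $E$ is a conjugate by an element of $\Pi$, and it also
lies in $\ker\psi$. Thus $M\subseteq\ker\psi$, and
$M\cap\Pi\subseteq\ker\pi=R$.
\end{pf}

\section{Proof of Theorems \ref{Mthm} and \ref{genus}}

The three preceding sections combine into a criterion in which the
number of points plays no role, except in the degree of the field.

\begin{thm}\label{criterion}
Let $X\subset U(\bQ)$ be a finite set containing $x_0$, and let $s$ be
an integer with $2\le s<d$ and $\#S_x+1\le s$ for all $x\in X$. Then
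there are a number field $K$ and a tower split at $X$ over $K$. For any
$m\ge2$ and $0<t<1/s$ satisfying \eqref{test}, we can take
$$
[K:\bQ]\le 2^{\,\#X\cdot s^m}.
$$
\end{thm}

\begin{pf}
As $d\ge s+1$ and $e\le1$, the value of $1-dt+et^2$ at $t=1/s$ is at
most $-1/s+1/s^2<0$. So it is still negative for some $t<1/s$, and then
\eqref{test} holds for all large $m$.

Take any such pair $t,m$. By Lemma \ref{generators}, the hypotheses of
Proposition \ref{infinite} are satisfied. Each $D_m(H_x)$ maps onto
$D_m(G)$, so we can apply Lemma \ref{tower} with $N_x=D_m(H_x)$.
Finally, \eqref{dim} gives
$[H_x:D_m(H_x)]\le2^{s+s^2+\dots+s^{m-1}}\le2^{s^m}$.
\end{pf}

\begin{lem}\label{hurwitz}
In case (a), let $(C_j)$ be a tower split at $X$ over $K$. Then
$g(C_j)\to\infty$, and for all $j$
$$
\#C_j(K)\ \ge\ \frac{2\,\#X}{n-1}\,g(C_j).
$$
\end{lem}

\begin{pf}
The map $C_j\to\bP^1$ has degree $2^j$ and is unramified outside $n+1$
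points. The Riemann--Hurwitz formula gives
$$
2g(C_j)-2\le-2\cdot2^j+(n+1)(2^j-1),
$$
that is, $2g(C_j)\le(n-1)(2^j-1)$. By (ii) we have
$\#C_j(K)\ge2^j\,\#X$, and the inequality follows.

By (iii), the function field of $C_n$ over $\Qbar$ is
$\Qbar(\sqrt{z-1},\dots,\sqrt{z-n})$. So for $j\ge n$ all the
ramification indices over $\Sigma$ are at least $2$, and
$$
2g(C_j)-2\ge2^j\left(\frac{n+1}2-2\right)=2^{j-1}(n-3).
$$
This tends to infinity, since $n\ge4$.
\end{pf}

\begin{pfof}{Mthm}
We work in case (a), with $n$ large, so $d=n$ and $e=0$. Let $X$ be the
set given by Lemma \ref{points}, and put
$$
s=\lfloor5n/6\rfloor,\qquad t=\frac{11}{10n},\qquad
m=\lceil24\log n\rceil .
$$
Then $1-dt=-1/10$, $st\le11/12$ and $\#X-1+dt\le n^2$. Since
$24\log(12/11)>2.08$, the left side of \eqref{test} is at most
$$
-\frac1{10}+12\,n^2\left(\frac{11}{12}\right)^m
\le-\frac1{10}+12\,n^{-0.08},
$$
which is negative for large $n$. Theorem \ref{criterion} gives a tower
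$(C_j)$ split at $X$ over a number field $K_n$ with
$$
[K_n:\bQ]\le2^{\,n^{m+2}}\le\exp(n^{25\log n}).
$$
As $\#X\ge n^2/8$, Lemma \ref{hurwitz} shows that $g(C_j)\to\infty$ and
that $\#C_j(K_n)\ge\frac n4g(C_j)$ for all $j$.
\end{pfof}

\begin{pfof}{genus}
We work in case (b), with $X=Y(\bQ)$, which is finite by Faltings'
theorem. There are at most $\gamma$ primes $p\le2\gamma$. So for every
$x\in X$ we have $\#S_x+1\le\gamma+1<2\gamma=d$, and Theorem
\ref{criterion} applies with $s=\gamma+1$. Since $\Sigma$ is empty, the
tower is unramified.
\end{pfof}

\begin{rem}
Moderate values of $n$ already give a ratio above $16$. In case (a)
take $n=101$, and let $X$ be the set of the $880$ integers in
$[-439,0]\cup[102,541]$. All the differences $x-b$, with $x\in X$ and
$1\le b\le101$, are nonzero and have absolute value at most $540$.
There are $99$ primes up to $540$, so Theorem \ref{criterion} applies
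with $s=100$. By Lemma \ref{hurwitz}, the resulting field satisfies
$A(K)\ge17.6$.
\end{rem}

\begin{rem}
No single tower can show that $A(K)=\infty$. If $C'\to C$ is a covering
of degree $\delta$ over $K$ and $g(C)\ge2$, then
$\#C'(K)\le\delta\,\#C(K)$ and $g(C')-1\ge\delta\,(g(C)-1)$. So the
ratio $\#C(K)/(g(C)-1)$ never increases along a tower.
\end{rem}

\begin{thebibliography}{99}

\bibitem{CHM1} L. Caporaso, J. Harris and B. Mazur, \emph{How many
rational points can a curve have?}, in: The moduli space of curves
(Texel Island, 1994), Progr. Math. 129, Birkh\"auser, 1995, 13--31.

\bibitem{CHM2} L. Caporaso, J. Harris and B. Mazur, \emph{Uniformity of
rational points}, J. Amer. Math. Soc. 10 (1997), 1--35.

\bibitem{CHM3} L. Caporaso, J. Harris and B. Mazur, \emph{Uniformity of
rational points: an up-date and corrections}, Tunis. J. Math. 4 (2022),
183--201.

\bibitem{Ch} P. Chenal, \emph{A proper arithmetic surface with infinite
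\'etale fundamental group}, arXiv:2610.05972.

\bibitem{DDMS} J. D. Dixon, M. P. F. du Sautoy, A. Mann and D. Segal,
\emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem{Er} M. Ershov, \emph{Golod--Shafarevich groups: a survey},
Internat. J. Algebra Comput. 22 (2012); arXiv:1206.0490.

\bibitem{FKV} G. Frey, E. Kani and H. V\"olklein, \emph{Curves with
infinite $K$-rational geometric fundamental group}, in: Aspects of
Galois theory, London Math. Soc. Lecture Note Ser. 256, Cambridge Univ.
Press, 1999, 85--118.

\bibitem{Go} E. S. Golod, \emph{Some problems of Burnside type}, in:
Proc. Internat. Congr. Math. (Moscow, 1966), Mir, 1968, 284--289.

\bibitem{GS} E. S. Golod and I. R. Shafarevich, \emph{On the class
field tower}, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964), 261--272.

\bibitem{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe
fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

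\bibitem{HMR} F. Hajir, C. Maire and R. Ramakrishna, \emph{Cutting
towers of number fields}, Ann. Math. Qu\'e. 45 (2021), 321--345;
arXiv:1901.04354.

\bibitem{Ih} Y. Ihara, \emph{Some remarks on the number of rational
points of algebraic curves over finite fields}, J. Fac. Sci. Univ.
Tokyo Sect. IA Math. 28 (1981), 721--724.

\bibitem{KL} N. M. Katz and S. Lang, \emph{Finiteness theorems in
geometric classfield theory}, Enseign. Math. 27 (1981), 285--319.

\bibitem{KP} T. Keller and C. Pagano, \emph{Golod--Shafarevich for
arithmetic surfaces}, arXiv:2610.06461.

\bibitem{Ko} H. Koch, \emph{Galois theory of $p$-extensions}, Springer,
2002.

\bibitem{Se} J.-P. Serre, \emph{Sur le nombre des points rationnels
d'une courbe alg\'ebrique sur un corps fini}, C. R. Acad. Sci. Paris
S\'er. I Math. 296 (1983), 397--402.

\bibitem{Vi} E. B. Vinberg, \emph{On the theorem concerning the
infinite-dimensionality of an associative algebra}, Izv. Akad. Nauk
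SSSR Ser. Mat. 29 (1965), 209--214.

\end{thebibliography}

\end{document}
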